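\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defini}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof }}{\mbox{}\hfill$\square$\par\medskip}
\newenvironment{named}[1]{\par\medskip\noindent{\bf #1 }\it}{\par\medskip}

\newcommand{\rz}{\mathbb{R}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\ie}{\mathrm{i}}
\newcommand{\Lz}{\mathrm{L}^2}
\newcommand{\He}{\mathrm{H}^1}
\newcommand{\Rq}{\mathrm{R}^q}
\newcommand{\Rqn}{\mathring{\mathrm{R}}^q}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\skp}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\rot}{rot}
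\DeclareMathOperator{\pdiv}{div}
\DeclareMathOperator{\imt}{Im}
\DeclareMathOperator{\ret}{Re}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{\sc Sharp Lower Bounds for the Number of Scattering Frequencies
of Generalized Maxwell Equations in Nonsmooth Exterior Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the poles of the solution operator of the time-harmonic generalized Maxwell
equations outside a Lipschitz obstacle in $\rz^N$. Perfect conductors and sound-soft and
sound-hard obstacles are special cases. For $N=3,7,11,\dots$ and every obstacle that is
star-shaped with respect to a ball, the number of poles of modulus at most $r$ has the exact
order $r^N$. The classical lower bound of Lax and Phillips has the order $r^{N-1}$.
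We obtain the order $r^N$ also for obstacles of any shape, up to a set of capacity zero in each
expanding family, and for all centrally symmetric convex bodies in every odd dimension $N\geq3$.\\
\\
{\bf AMS MSC-Classifications} 35P25, 35B34, 35Q61, 78A45
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $\Omega=\rz^N\setminus K$ be the exterior of a compact obstacle $K$.
The subject of this paper is the solution operator
$$\cL_\omega:(F,G)\longmapsto(E,H)$$
of the generalized time-harmonic Maxwell equations with the boundary condition of a perfect conductor,
\begin{equation}\label{maxwell}
\pdiv H+\ie\omega E=F,\qquad\rot E+\ie\omega H=G\quad\text{in }\Omega,
\qquad\gamma_\tau E=0\quad\text{on }\partial\Omega.
\end{equation}
Our notation is that of Pauly \cite{pauly}. Thus $E,F$ are $q$-forms, $H,G$ are $(q+1)$-forms,
$\rot$ is the exterior derivative, $-\pdiv$ is its formal adjoint and $\gamma_\tau$ is the tangential trace.
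We abbreviate the differential equations by $(M+\ie\omega)(E,H)=(F,G)$.
Classical electromagnetism is the case $N=3$, $q=1$. The cases $q=0$ and $q=N-1$ are
the Dirichlet and the Neumann problem for Helmholtz' equation.

For $\imt\omega>0$ problem \eqref{maxwell} is uniquely solvable in $\Lz$.
If $N$ is odd, then $\cL_\omega$, regarded as a map from $\Lz$-data with bounded support to
$\Lz_{\rm loc}(\overline\Omega)$, has a meromorphic continuation to $\cz\setminus\{0\}$.
Its poles are the `scattering frequencies' or `resonances'. As usual the multiplicity $m(\omega)$
is the rank of the residue, and we put
$$n(r):=\sum_{1\leq|\omega|\leq r}m(\omega).$$

In a bounded domain two facts describe the solution operator. Near $\omega=0$ it is given by a
Neumann series of the static solution operator, and its poles are counted by Weyl's law.
The exterior counterpart of the first fact was found by Weck and Witsch \cite{weckwitsch} for
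Helmholtz' equation and by Pauly \cite{pauly} for Maxwell's equations, with the behavior of waves
for large times as a motivation. The scattering frequencies are the complex frequencies of the damped
oscillations in which such waves are expanded, see Lax and Phillips \cite{lpbook} and Baum \cite{baum}.
Here we ask for the counterpart of the second fact: does $n(r)$ have the order $r^N$ of Weyl's law?

Most of the earlier work concerns scalar equations. Melrose \cite{melrose} proved $n(r)\leq Cr^N$ for obstacles,
and this bound was extended to other perturbations by Zworski \cite{zworski},
Sj\"ostrand and Zworski \cite{szscaling} and Vodev \cite{vodev}.
The order $r^N$ is attained by balls, see Stefanov \cite{stefanovball}, and by trapping obstacles with
sufficiently many quasimodes \cite{stefanovquasi}.
The general lower bound goes back to 1969. Lax and Phillips \cite{lp} found at least $cr^{N-1}$
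scattering frequencies on the imaginary axis and showed that for star-shaped obstacles this axis carries
no more than $Cr^{N-1}$ of them. Beale \cite{beale} extended their method to other boundary value problems,
including Maxwell's. For strictly convex obstacles with pinched curvature, Sj\"ostrand and Zworski \cite{szconvex}
counted the poles in bands near the real axis, which again gives the order $r^{N-1}$.

Closest to our results are those of Christiansen. In odd dimensions she proved
$\limsup\log n(r)/\log r=N$ for the Dirichlet problem outside a generic star-shaped obstacle \cite{chrgeneric}.
In even dimensions, where the poles lie on the Riemann surface of the logarithm, she obtained lower bounds
of maximal order for all smooth obstacles \cite{chreven,chrsharp}.
As far as we know, in three dimensions the order $r^3$ had not been established for any given convex
obstacle other than a ball. We refer to \cite{survey,dz} for the general theory and to
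Oltman, Spence, Wunsch and Zou \cite{oswz} for recent high frequency estimates for \eqref{maxwell}.

The scattering frequencies are zeros of a determinant of order $N$. A lower bound for their number
meets three difficulties:
\begin{enumerate}
\item The determinant has to be estimated from below, although the underlying operators are not selfadjoint.
\item On the imaginary axis the problem becomes selfadjoint, and the determinant is essentially a product
of real factors $1+\mu_j$. But these factors pass through zero, and a single one that stays extremely
close to zero could cancel all the others.
\item Growth alone does not produce zeros, as the function $\exp(\ie\omega^N)$ shows.
\end{enumerate}

We work under the following\\[2mm]
{\bf General Assumptions:}
\begin{itemize}
\item The dimension $N\geq3$ is odd and $0\leq q\leq N-1$. We write $U_r$ for the open ball of radius $r$
about the origin, $S$ for the unit sphere, $|K|$ for the volume of $K$ and $v_d$ for the volume of the unit ball
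in $\rz^d$. We set
$$\kappa:=\binom{N-1}{q}\frac{v_N}{(2\pi)^N},\qquad\beta:=\frac{2v_{N-1}}{v_N}>1.$$
\item An `obstacle' is the closure $K$ of a nonempty bounded open set with Lipschitz boundary,
such that $\rz^N\setminus K$ is connected. We call it `star-shaped' if it is star-shaped with respect to
every point of some ball. Every convex body is such an obstacle.
\item An `expanding family' is a family of compact sets $K_t$, $0\leq t\leq1$, such that for some $a>0$
\begin{equation}\label{expanding}
K_t+\overline{U}_{a(t'-t)}\subset K_{t'},\qquad0\leq t<t'\leq1.
\end{equation}
\item By $\vartheta(\omega):=|\arg(\ie\omega)|\in[0,\pi]$ we denote the angle between $\omega$ and
the negative imaginary axis. The letters $c,C$ stand for positive constants.
\end{itemize}

Our answer to these difficulties has three parts:
\begin{enumerate}
\item A sum rule expresses a weighted count of the scattering frequencies by two terms, the
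determinant on the imaginary axis and the volume of $K$. The volume term is positive if
$N\equiv3\pmod4$. (See Theorem \ref{sumrule}.)
\item Averaging a source over a small sphere increases the modulus of each eigenvalue $\mu_j$ by a definite factor.
Hence the eigenvalues cannot linger near $-1$ while the obstacle expands, and the small factors
of the determinant are negligible on average. (See Lemmas \ref{motion} and \ref{cartan}.)
\item For centrally symmetric convex bodies the large factors outweigh the volume term,
whatever its sign. (See Lemma \ref{large}.)
\end{enumerate}

\begin{named}{Main Theorem}
Let $K$ be an obstacle. Then $n(r)\leq Cr^N$. Suppose in addition that one of the following holds:
\begin{itemize}
\item[\bf(i)] $N\equiv3\pmod4$ and $K$ is star-shaped.
\item[\bf(ii)] $N\equiv3\pmod4$ and $K=K_t$ with $t\notin Z$, where $(K_t)$ is any expanding family and
$Z\subset[0,1]$ is a set of logarithmic capacity zero determined by the family.
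\item[\bf(iii)] $K$ is convex and centrally symmetric.
\end{itemize}
Then for all sufficiently large $r$
\begin{equation}\label{order}
c\,r^N\leq n(r)\leq C\,r^N,
\end{equation}
and the lower bound remains true if only the poles with $\sin N\vartheta(\omega)>0$ are counted. Moreover,
\begin{equation}\label{density}
\liminf_{r\to\infty}\frac{1}{\log r}\sum_{1\leq|\omega|\leq r}m(\omega)\frac{\sin N\vartheta(\omega)}{|\omega|^N}
\geq2N\alpha\,\kappa|K|,
\end{equation}
where $\alpha:=1$ in the cases {\rm(i)}, {\rm(ii)} and $\alpha:=\beta-\sin(N\pi/2)>0$ in the case {\rm(iii)}.
\end{named}

All poles satisfy $\vartheta\leq\pi/2$. So in three dimensions we obtain

\begin{named}{Corollary}
Let $K\subset\rz^3$ be a star-shaped obstacle, for instance any convex body, which is perfectly conducting,
sound-soft or sound-hard. Then the number of its scattering frequencies with $1\leq|\omega|\leq r$
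has the exact order $r^3$, and so has the number of those with $0<\vartheta(\omega)<\pi/3$.
\end{named}

\begin{named}{Remark A}
By Weyl's law the sum of $|\omega|^{-N}$ over the positive and negative eigenfrequencies of the
interior of $K$ with $1\leq|\omega|\leq r$ is asymptotic to $2N\kappa|K|\log r$.
In the cases {\rm(i)} and {\rm(ii)} the obstacle therefore has, in logarithmic mean, at least as many
scattering frequencies as it has eigenfrequencies as a cavity.
\end{named}

\begin{named}{Remark B}
Case {\rm(ii)} involves no condition on shape, topology or trapping. Moving any obstacle for a short time along a smooth
vector field that is uniformly transversal to its boundary and points outwards gives an expanding family of obstacles.
Finitely many disjoint balls with fixed centers and a common radius as parameter are another example.
Sets of capacity zero have Hausdorff dimension zero.
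\end{named}

\begin{named}{Remark C}
Several ingredients are adapted from earlier work. The upper bounds for determinants follow
\cite{melrose,zworski,vodev}. The selfadjoint problem on the imaginary axis and its monotone dependence on the obstacle
are due to Lax and Phillips \cite{lp}, and Lemma \ref{motion} is a quantitative form of their principle.
In even dimensions Christiansen used this monotonicity in \cite{chreven} and the volume term in \cite{chrsharp}.
Polar exceptional sets appear in her work on potentials \cite{chrpot}.
The sum rule is a variant of Carleman's formula \cite{levin}.
\end{named}

\begin{named}{Remark D}
We do not show that $Z$ is empty, so \eqref{order} for every obstacle remains open.
For $N\equiv1\pmod4$ our lower bound covers only case {\rm(iii)}.
We also leave open whether $n(r)/r^N$ converges.
\end{named}

\section{Sources on the obstacle}

The assertions of the Main Theorem are invariant under translations and dilations.
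From now on all obstacles and all members of expanding families are therefore assumed to lie in $U_1$.

Let $\Rq$ be the Hilbert space of $q$-forms $E\in\Lz(\rz^N)$ with $\rot E\in\Lz(\rz^N)$.
For open $D\subset\rz^N$ let $\Rqn(D)$ be the closure in $\Rq$ of the test forms supported in $D$.
The boundary condition in \eqref{maxwell} means $E\in\Rqn(\Omega)$.
Primes denote antidual spaces, and $\skp{\cdot}{\cdot}$ extends the scalar product of $\Lz$.
The elements of $(\Rq)'$ are the distributions $F+\pdiv G$ with $F,G\in\Lz$.
With $A:=-\pdiv\rot$ and $\omega\neq0$ the differential equations in \eqref{maxwell} are equivalent to
\begin{equation}\label{second}
(A-\omega^2)E=\psi:=\ie\omega F-\pdiv G,\qquad\ie\omega H=G-\rot E.
\end{equation}

The outgoing fundamental solution of $-\Delta-\omega^2$ is
$$\Phi_\omega(x)=|x|^{2-N}p(-\ie\omega|x|)\,e^{\ie\omega|x|}$$
with a real polynomial $p$. Convolution with $\Phi_\omega$ is an entire family of maps from
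compactly supported $\Lz$-functions to $\mathrm{H}^2_{\rm loc}$, see \cite[section 3.1]{dz}.
For compactly supported $\phi\in(\Rq)'$ we put
$$P_\omega\phi:=(\id+\omega^{-2}\rot\pdiv)(\Phi_\omega*\phi),\qquad\omega\in\cz\setminus\{0\}.$$
Since $\rot\rot=0$ and $\pdiv\pdiv=0$, this form lies in $\Rq_{\rm loc}$ and is holomorphic in $\omega$.
From $\Delta=\pdiv\rot+\rot\pdiv$ we get $(A-\omega^2)P_\omega\phi=\phi$, and also $P_\omega(A-\omega^2)E=E$
for compactly supported $E\in\Rq$. For $\imt\omega>0$ the operator $P_\omega$ agrees with the inverse of
$A-\omega^2:\Rq\to(\Rq)'$.

\begin{defini}\label{sources}
Fix a smooth function $\chi_0$ with compact support in $U_2$ and $\chi_0=1$ on $U_1$.
For any compact set $K\subset U_1$ let
$$X_K:=\{\phi\in(\Rq)':\supp\phi\subset K\},\qquad Y_K:=\Rq/\Rqn(\rz^N\setminus K).$$
We denote by $\gamma E\in Y_K$ the class of $\chi_0E$ and define
$$\cG_\omega:=\gamma P_\omega:X_K\longrightarrow Y_K.$$
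\end{defini}

\begin{rem}
The space $X_K$ is the annihilator of $\Rqn(\rz^N\setminus K)$, so $X_K$ and $Y_K$ are dual to each other.
There is a bounded linear map $f\mapsto\tilde f$ from $Y_K$ to $\Rq$ with $\gamma\tilde f=f$ and
$\supp\tilde f\subset\supp\chi_0$. For $q=0$ the operator $\cG_\omega$ is the first kind integral operator
studied in \cite{caetano,cws}.
\end{rem}

Let $s_1\geq s_2\geq\dots$ denote the singular values of a compact operator.

\begin{lem}\label{singular}
Let $z\in\cz$, and let $\Theta$ be a linear map from a Hilbert space to $q$-forms. Suppose that for $\|f\|\leq1$
the Euclidean components of $\Theta f$ solve $\Delta u=zu$ and are holomorphic and bounded by $b$ in
$\{y\in\cz^N:|y|<4\}$. Then, as a map into $\He(U_2)$,
$$s_j(\Theta)\leq Cb\exp\big(-cj^{1/(N-1)}\big)$$
with constants depending only on $N$.
\end{lem}

\begin{rem}
We shall combine this with the estimates
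\begin{equation}\label{sums}
\sum_j\min\big\{1,e^{L-cj^{1/(N-1)}}\big\}\leq CL^{N-1},\qquad
\sum_j\log\big(1+e^{L-cj^{1/(N-1)}}\big)\leq CL^N
\end{equation}
for $L\geq1$. They follow by splitting the sums at $j=(2L/c)^{N-1}$.
\end{rem}

\begin{proof}
Let $\pi_k$ project each component, on each sphere about the origin, onto the spherical harmonics of degree
at most $k$. This is an orthogonal projection in $\He(U_2)$. On solutions of $\Delta u=zu$ its rank is
at most $C(k+1)^{N-1}$, because the coefficient of each spherical harmonic is a multiple of the regular solution
of a Bessel equation. Moreover, $\pi_k$ fixes the Taylor polynomial $u_k$ of degree $k$ of $u=\Theta f$.
By Cauchy's estimates $|u-u_k|\leq Cb(3/4)^k$ for complex $|y|\leq3$. Hence
$$\|u-\pi_ku\|_{\He(U_2)}\leq\|u-u_k\|_{\He(U_2)}\leq Cb(3/4)^k,$$
which proves the lemma.
\end{proof}

\subsection{Comparison with a bounded domain}

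We need two known theorems. For a bounded Lipschitz domain $D$ consider the selfadjoint operator $A$ in $\Lz(D)$
belonging to the quadratic form $\|\rot E\|^2$ on $\Rqn(D)$. For $\omega\neq0$ let $m_D(\omega)$ be the dimension of the kernel
of $A-\omega^2$, and let $n_D(r):=\sum_{0<\omega\leq r}m_D(\omega)$.

\begin{theo}[Weyl's law]\label{weyl}
The nonzero spectrum of this operator is discrete, and $n_D(r)=\kappa|D|r^N+o(r^N)$ as $r\to\infty$.
\end{theo}

For $q=0$ and $q=N-1$ this is classical. In general the discreteness follows from the compactness theorem of
Weck \cite{weck} and Picard \cite{picard}. The asymptotic formula is due to Birman and Solomyak \cite{bs} for $N=3$;
for arbitrary $N$ see \cite{df,filonov}.

We call an operator function `admissible' if it is meromorphic, has a meromorphic inverse,
and all coefficients of the principal parts of both have finite rank. The constant terms of its Laurent series are then
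Fredholm operators. The following facts are due to Gohberg and Sigal \cite{gs}, see also \cite[appendix C]{dz}.

\begin{theo}\label{gohberg}
Near any point $\omega_0$ an admissible function can be brought into the form
${\rm diag}\big((\omega-\omega_0)^{k_1},\dots,(\omega-\omega_0)^{k_l}\big)\oplus\id$, with integers $k_j$,
by holomorphic invertible factors on both sides. The number $\ind_{\omega_0}:=\sum k_j$ is additive under products.
If the function is the identity plus a meromorphic family of trace class operators, then $\ind_{\omega_0}$ is the order
$\ord_{\omega_0}$ of its determinant, poles being counted negatively.
\end{theo}

For the rest of this section let $K$ be an obstacle and $B:=U_{11}$. For $D=B$ and $D=B\setminus K$ let
$P^D_\omega:\Rqn(D)'\to\Rqn(D)$ be the inverse of $A-\omega^2$. By the spectral theorem it is even and
meromorphic in $\cz\setminus\{0\}$, its poles are real and simple with residues of finite rank, and
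\begin{equation}\label{resolvent}
\|P^D_\omega\|\leq\sup_{t\geq0}\frac{1+t^2}{|t^2-\omega^2|}\leq C\frac{|\omega|}{|\imt\omega|},\qquad|\omega|\geq1.
\end{equation}

\begin{lem}\label{reference}
The function $\cG^B_\omega:=\gamma P^B_\omega:X_K\to Y_K$ is admissible in $\cz\setminus\{0\}$, and
$$\ind_{\omega_0}\cG^B=m_{B\setminus K}(\omega_0)-m_B(\omega_0).$$
Its inverse is given, in the sense of distributions in $B$, by
\begin{equation}\label{inverse}
(\cG^B_\omega)^{-1}f=(A-\omega^2)\big(\tilde f-P^{B\setminus K}_\omega(A-\omega^2)\tilde f\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\omega$ be a pole of neither resolvent. The right hand side $\phi$ of \eqref{inverse} vanishes in $B\setminus K$,
so $\phi\in X_K$, and $\gamma P^B_\omega\phi=\gamma\tilde f=f$. If $\cG^B_\omega\phi=0$, then $P^B_\omega\phi$
lies in $\Rqn(B\setminus K)$ and solves the homogeneous equation in $B\setminus K$, so $\phi=0$.
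This proves \eqref{inverse} and the admissibility.

Both $\cG^B$ and its inverse have at most simple poles. By the normal form in Theorem \ref{gohberg} the index is thus
the rank of the residue of the inverse minus the rank of the residue of $\cG^B$. Only real $\omega_0$ matter.
Let $(e_k)$ and $(e'_k)$ be orthonormal bases of the kernels of $A-\omega_0^2$ for $B$ and $B\setminus K$,
and let $\phi_k:=(A-\omega_0^2)e'_k$ in $B$, so that $\phi_k\in X_K$. Up to nonzero factors the residues of $\cG^B$ and of its inverse are
$$\phi\longmapsto\sum_k\skp{\phi}{\gamma e_k}\,\gamma e_k,\qquad f\longmapsto\sum_k\overline{\skp{\phi_k}{f}}\,\phi_k.$$
A linear relation between the $\gamma e_k$, or between the $\phi_k$, yields a solution of $(A-\omega_0^2)e=0$ in $B$
that vanishes in the interior of $K$. Such a solution satisfies $\pdiv e=0$, hence Helmholtz' equation,
so it is analytic and vanishes identically. The two ranks are therefore $m_B(\omega_0)$ and $m_{B\setminus K}(\omega_0)$.
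\end{proof}

Fix a smooth function $\chi$ with compact support in $B$ and $\chi=1$ on $U_{10}$, and define
$$T_\omega:=(A\chi-\chi A)P_\omega:X_K\longrightarrow\Lz(B).$$
Then $\chi P_\omega\phi=P^B_\omega(\phi+T_\omega\phi)$ for $\phi\in X_K$. Applying $\gamma$ gives
\begin{equation}\label{factor}
\cG_\omega=\cG^B_\omega(\id+\cK_\omega),\qquad\cK_\omega:=(\cG^B_\omega)^{-1}\gamma P^B_\omega T_\omega.
\end{equation}

\begin{lem}\label{determinant}
The operators $\cK_\omega$ form a meromorphic trace class family in $\cz\setminus\{0\}$. The determinant
$$d(\omega):=\det(\id+\cK_\omega)$$
satisfies $d(\ie r)\to1$ as $r\to+\infty$ and
\begin{equation}\label{growth}
\log|d(\omega)|\leq C\Big(|\omega|+\log^+\frac{1}{|\imt\omega|}\Big)^N,\qquad|\omega|\geq1.
\end{equation}
\end{lem}

\begin{proof}
The kernel of $T_\omega$ is a combination of derivatives of $\Phi_\omega(x-y)$ with $10\leq|x|\leq11$.
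It solves Helmholtz' equation in $y$. For complex $|y|\leq4$ we have $\ret\sum(x_k-y_k)^2\geq36-16$,
so the kernel is holomorphic there, and for $|\omega|\geq1$ it is bounded by $e^{C|\omega|}$.
Since $|\skp{\phi}{\chi_0u}|\leq C\|\phi\|\,\|u\|_{\He(U_2)}$, Lemma \ref{singular} applied to the adjoint shows
$$s_j(T_\omega)\leq\exp\big(C|\omega|-cj^{1/(N-1)}\big),\qquad|\omega|\geq1.$$
A bound of this kind holds locally uniformly for all $\omega\neq0$, so $T_\omega$ is holomorphic in the trace norm.
By \eqref{resolvent} and \eqref{inverse} the factor in front of $T_\omega$ in $\cK_\omega$ has norm at most
$C|\omega|^6|\imt\omega|^{-2}$. Now \eqref{growth} follows from Weyl's inequality
$|d(\omega)|\leq\prod_j(1+s_j(\cK_\omega))$ and \eqref{sums}.

For $\omega=\ie r$ and real $|y|\leq2$ the kernel and its first derivatives are $\cO(e^{-7r})$.
Thus $\|T_{\ie r}\|\leq Ce^{-7r}$, and by \eqref{sums} the trace norm of $T_{\ie r}$ is $\cO(r^{N-1}e^{-7r})$.
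Hence $d(\ie r)\to1$.
\end{proof}

\begin{theo}\label{zeros}
The operator $\cL_\omega$ has a meromorphic continuation to $\cz\setminus\{0\}$, and for all $\omega_0\neq0$
$$\ord_{\omega_0}d=m(\omega_0)+m_B(\omega_0)-m_{B\setminus K}(\omega_0).$$
\end{theo}

\begin{proof}
By Lemma \ref{determinant} and the meromorphic Fredholm theorem, $\id+\cK$ is admissible.
By \eqref{factor} so is $\cG$. Extend $(F,G)$ to $K$ in any way as $\Lz$-forms, take $\psi$ from \eqref{second} and put
\begin{equation}\label{solution}
\phi:=\cG_\omega^{-1}\gamma P_\omega\psi,\qquad E:=P_\omega(\psi-\phi),\qquad H:=(\ie\omega)^{-1}(G-\rot E).
\end{equation}
Then $\gamma E=0$, and \eqref{second} holds in $\Omega$. For $\imt\omega>0$ the restriction of $(E,H)$ to $\Omega$
is therefore $\cL_\omega(F,G)$. So \eqref{solution} is the continuation, and its principal parts have finite rank.
In view of \eqref{factor}, Theorem \ref{gohberg} and Lemma \ref{reference} it remains to show
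$\ind_{\omega_0}\cG=m(\omega_0)$.

Let $\mathcal P$ be the space of principal parts at $\omega_0$ of $\cL_\omega(F,G)$, where now $(F,G)$ may depend
holomorphically on $\omega$ with uniformly bounded support. Since $\cG$ is holomorphic, the normal form shows that
$\ind_{\omega_0}\cG$ is the dimension of the space of principal parts of $\phi=\cG^{-1}f$ with holomorphic $f$.
Every such $f$ occurs as $\gamma P_\omega\psi$ in \eqref{solution}, namely for $(F,G)=(\ie\omega\tilde f,\rot\tilde f)$.
The principal part of $\phi$ determines that of $(E,H)$ in $\Omega$. The converse holds because $E$ vanishes on $K$
and $\phi=\psi-(A-\omega^2)E$. Hence $\ind_{\omega_0}\cG=\dim\mathcal P$.

If $\sum_{k\geq1}u_k(\omega-\omega_0)^{-k}$ belongs to $\mathcal P$, the differential equation gives
$u_{k+1}=\ie(M+\ie\omega_0)u_k$. So $\mathcal P$ is isomorphic to the space of the residues $u_1$.
This space is the sum of the ranges of the coefficients $L_k$ of $(\omega-\omega_0)^{-k}$ in $\cL_\omega$, $k\geq1$.
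For pairs $w$ of test forms in $\Omega$ the identity $\cL_\omega(M+\ie\omega)w=w$ gives $L_{k+1}w=\ie L_k(M+\ie\omega_0)w$.
Test forms are dense and the ranks are finite, so the range of $L_{k+1}$ lies in that of $L_k$.
Therefore $\dim\mathcal P$ is the rank of $L_1$, which is $m(\omega_0)$.
\end{proof}

\section{Counting the scattering frequencies}

The proof of the Main Theorem is divided as follows:
\begin{description}
\item[\sf step one:] the upper bound and a sum rule, for all obstacles
\item[\sf step two:] the small factors of the determinant on the imaginary axis
\item[\sf step three:] the large factors, needed only in case (iii)
\item[\sf step four:] the lower bounds
\end{description}

\subsection{First step}

\begin{lem}\label{upper}
For every obstacle and all $r\geq2$
$$n(r)\leq Cr^N,\qquad\int_0^{2\pi}\big|\log|d(re^{\ie\theta})|\big|\,d\theta\leq Cr^N.$$
\end{lem}

\begin{proof}
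Choose $r_0\in[1,2]$ such that $d$ has no zeros or poles on $|\omega|=r_0$. Let $n_+(t)$ and $n_-(t)$ count its zeros
and poles in $r_0<|\omega|\leq t$. Jensen's formula for an annulus reads
$$\frac{1}{2\pi}\int_0^{2\pi}\log|d(re^{\ie\theta})|\,d\theta=\int_{r_0}^r\frac{n_+(t)-n_-(t)}{t}\,dt+\cO(\log r).$$
By \eqref{growth} the integral of $\log^+|d(re^{\ie\theta})|$ is $\cO(r^N)$. By Theorems \ref{weyl} and \ref{zeros} we have
$n_-(t)\leq2n_{B\setminus K}(t)=\cO(t^N)$. Hence the integral of the negative part of $\log|d(re^{\ie\theta})|$ and
$\int_{r_0}^rn_+(t)\,dt/t$ are both $\cO(r^N)$. This gives the second assertion and $n_+(r)=\cO(r^N)$.
Finally, $n(r)\leq n_+(r)+2n_{B\setminus K}(r)+\cO(1)$.
\end{proof}

By Theorem \ref{zeros} the function $d$ has neither zeros nor poles in the upper half plane. We may thus define
$$\delta_K(r):=\frac{d(-\ie r)}{d(\ie r)},\qquad r>0.$$
Furthermore, we put
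\begin{equation}\label{nu}
\nu(r):=n_B(r)-n_{B\setminus K}(r)=\kappa|K|r^N+o(r^N).
\end{equation}
Fix a smooth function $\eta:\rz\to[0,1]$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$.
For $2\leq\rho\leq R/4$ the function
$$\zeta(r):=\eta(r/\rho)\big(1-\eta(2r/R)\big)$$
is supported in $[\rho,R]$ and equals $1$ on $[2\rho,R/2]$.

\begin{theo}[sum rule]\label{sumrule}
For every obstacle, uniformly in $2\leq\rho\leq R/4$,
\begin{align*}
&\sum_{\rho\leq|\omega|\leq R}m(\omega)\frac{\sin N\vartheta(\omega)}{|\omega|^N}\\
&\qquad=N\int_\rho^R\zeta(r)\Big(\frac1\pi\log|\delta_K(r)|-2\sin\frac{N\pi}{2}\,\nu(r)\Big)\frac{dr}{r^{N+1}}+\cO(1).
\end{align*}
\end{theo}

\begin{proof}
Consider the compactly supported Lipschitz function
$$\Psi(\omega):=\zeta(|\omega|)\,|\omega|^{-N}\sin N\vartheta(\omega).$$
Off the imaginary axis $|\omega|^{-N}\sin N\vartheta$ is harmonic. There $\Delta\Psi$ is $\cO(|\omega|^{-N-2})$ and is supported
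in the annuli $\rho\leq|\omega|\leq2\rho$ and $R/2\leq|\omega|\leq R$.
Since $N$ is odd, $\sin N\vartheta=\sin N(\pi-\vartheta)$. So the jump of the normal derivative contributes
to $\Delta\Psi$ the measure $2N\zeta(r)r^{-N-1}dr$ on each half of the imaginary axis.

Near $\supp\Psi$ the function $\log|d|$ is a harmonic function plus a finite sum of terms
$(\ord_{\omega_0}d)\log|\omega-\omega_0|$. The integral of $\log|\omega-\omega_0|$ with respect to $\Delta\Psi$
equals $2\pi\Psi(\omega_0)$ for every $\omega_0$, because both expressions are continuous in $\omega_0$ and agree as
distributions. Using Lemma \ref{upper} on the two annuli we obtain
$$2\pi\sum_\omega(\ord_\omega d)\,\Psi(\omega)=2N\int\zeta(r)\log|d(\ie r)d(-\ie r)|\frac{dr}{r^{N+1}}+\cO(1).$$
Here $d(\ie r)d(-\ie r)=d(\ie r)^2\delta_K(r)$, and $\log|d(\ie r)|$ is bounded for $r\geq2$ by Lemma \ref{determinant}.
By Theorem \ref{zeros} the sum on the left equals
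$$\sum_\omega m(\omega)\Psi(\omega)+2\sin\frac{N\pi}{2}\int\zeta(r)r^{-N}d\nu(r).$$
Partial integration turns the last integral into $N\int\zeta(r)\nu(r)r^{-N-1}dr+\cO(1)$.
Finally, as $n(r)\leq Cr^N$, replacing $\zeta$ by the characteristic function of $[\rho,R]$ changes
$\sum m(\omega)\Psi(\omega)$ by $\cO(1)$.
\end{proof}

\subsection{Second step}

Let $r\geq1$. The function $\Phi_{-\ie r}-\Phi_{\ie r}$ is a nonzero real radial solution of $\Delta u=r^2u$ in the
whole space. By scaling it follows that
\begin{equation}\label{difference}
\Phi_{-\ie r}(x)-\Phi_{\ie r}(x)=c_Nr^{N-2}\int_Se^{rx\cdot\xi}\,d\xi
\end{equation}
with a real constant $c_N\neq0$. On constant forms multiplied by $e^{rx\cdot\xi}$ the operator $\id-r^{-2}\rot\pdiv$ acts as
$\Pi(\xi):=\id-\xi\wedge\iota_\xi$, where $\iota_\xi$ is the interior product.
This is an orthogonal projection of rank $\binom{N-1}{q}$ with $\Pi(-\xi)=\Pi(\xi)$.
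For compactly supported $\phi\in(\Rq)'$ we write $\hat\phi(\xi):=\int e^{rx\cdot\xi}\phi(x)\,dx$ and introduce the
Hermitian forms
\begin{align}
g_r(\phi)&:=\skp{\phi}{P_{\ie r}\phi}=\sup_{0\neq E\in\Rq}\frac{|\skp{\phi}{E}|^2}{\|\rot E\|^2+r^2\|E\|^2},\label{formg}\\
h_r(\phi)&:=\skp{\phi}{(P_{-\ie r}-P_{\ie r})\phi}=c_Nr^{N-2}\int_S\skp{\hat\phi(\xi)}{\Pi(\xi)\hat\phi(-\xi)}\,d\xi.\label{formh}
\end{align}
Neither form depends on an obstacle. Note that $r^{-2}\|\phi\|^2\leq g_r(\phi)\leq\|\phi\|^2$ for the norm of $(\Rq)'$.

\begin{defini}\label{eigenvalues}
For compact $K\subset U_1$ let $Q_{K,r}$ be the selfadjoint operator that represents $h_r$ in the Hilbert space $(X_K,g_r)$.
We denote its eigenvalues by $\mu_j(K,r)$, ordered by decreasing modulus. The moduli of the negative ones are denoted by
$\lambda_1(K,r)\geq\lambda_2(K,r)\geq\dots$, completed by zeros if necessary. We call
$$\Gamma_K(r):=\sum_j\log^+|\mu_j|,\qquad\ell_K(r):=-\sum_j\log\big(1-\min\{\lambda_j,\lambda_j^{-1}\}\big)\in[0,\infty]$$
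the `gain' and the `loss'.
\end{defini}

The next lemma justifies this definition.

\begin{lem}\label{product}
The operator $Q_{K,r}$ is of trace class, and uniformly in $K\subset U_1$ and $r\geq1$
\begin{equation}\label{fewfactors}
\sum_j\min\{1,|\mu_j(K,r)|\}\leq Cr^{N-1}.
\end{equation}
If $K$ is an obstacle, then $\delta_K(r)=\prod_j(1+\mu_j(K,r))$ and
\begin{equation}\label{gainloss}
\log|\delta_K(r)|\geq\Gamma_K(r)-\ell_K(r).
\end{equation}
\end{lem}

\begin{proof}
The map $\cG_{\ie r}$ is the Riesz isomorphism of $(X_K,g_r)$, so
$Q_{K,r}=\cG_{\ie r}^{-1}(\cG_{-\ie r}-\cG_{\ie r})$ and $\|\cG_{\ie r}^{-1}\|\leq r^2$.
By \eqref{difference}, Lemma \ref{singular} applies to $P_{-\ie r}-P_{\ie r}$ on $X_K$ with $b=e^{Cr}$.
Thus $|\mu_j|\leq\exp(Cr-cj^{1/(N-1)})$, and \eqref{sums} gives \eqref{fewfactors}.
Since $\cG^B$ is even, \eqref{factor} shows
$$\id+\cK_{-\ie r}=(\id+\cK_{\ie r})(\id+Q_{K,r}),$$
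which proves the product formula. Finally, \eqref{gainloss} follows from $1+\mu\geq\max\{1,\mu\}$ for $\mu\geq0$ and
$|1-\lambda|=\max\{1,\lambda\}(1-\min\{\lambda,\lambda^{-1}\})$ for $\lambda>0$.
\end{proof}

\begin{lem}\label{motion}
Let $K,K'\subset U_1$ be compact and $K+\overline U_\varepsilon\subset K'$. Then for all $j$
$$\lambda_j(K',r)\geq\Big(1+\frac{r^2\varepsilon^2}{N}\Big)\lambda_j(K,r).$$
\end{lem}

\begin{proof}
Let $\sigma$ be the uniform probability measure on the sphere $|x|=\varepsilon$.
Convolution with $\sigma$ maps $X_K$ into $X_{K'}$. It is an average of translations, so \eqref{formg} gives
$g_r(\sigma*\phi)\leq g_r(\phi)$. On the other hand it multiplies $\hat\phi(\xi)$ by the number
$$\tau:=\int\cosh(rx_1)\,d\sigma(x)\geq1+\frac{r^2\varepsilon^2}{2N},$$
which does not depend on $\xi\in S$. Thus $h_r(\sigma*\phi)=\tau^2h_r(\phi)$ by \eqref{formh}.

We may assume $\lambda:=\lambda_j(K,r)>0$. On some $j$-dimensional subspace of $X_K$ we have $-h_r\geq\lambda g_r$. There
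$$-h_r(\sigma*\phi)\geq\tau^2\lambda\,g_r(\phi)\geq\tau^2\lambda\,g_r(\sigma*\phi).$$
By the first inequality the convolution is injective on this subspace.
The max-min principle now yields $\lambda_j(K',r)\geq\tau^2\lambda$.
\end{proof}

\begin{lem}\label{cartan}
Let $(K_t)$ be an expanding family. For every $r\geq1$ there are $J\leq Cr^{N-1}$ points $t_1,\dots,t_J\in[0,1]$ such that
$$\ell_{K_t}(r)\leq Cr^{N-1}+2\sum_{j=1}^J\log\frac{1}{|t-t_j|},\qquad0\leq t\leq1.$$
The constant $C$ depends only on $N$ and on the number $a$ in \eqref{expanding}.
\end{lem}

\begin{proof}
Write $\lambda_j(t):=\lambda_j(K_t,r)$ and $b:=\min\{1,a^2/N\}$. By Lemma \ref{motion}
\begin{equation}\label{speed}
\lambda_j(t')\geq\big(1+b(t'-t)^2\big)\lambda_j(t),\qquad t<t'.
\end{equation}
Let $J$ be the number of indices with $\lambda_j(1)>1/2$. By \eqref{fewfactors} we have $J\leq Cr^{N-1}$,
and the indices $j>J$ contribute at most $2\sum_{j>J}\lambda_j(1)\leq Cr^{N-1}$ to the loss.

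For $j\leq J$ let $t_j$ be the infimum of the $t$ with $\lambda_j(t)\geq1$, and $t_j:=1$ if there is none.
If $t>t_j$, we apply \eqref{speed} between $t''\in(t_j,t)$ and $t$, use $\lambda_j(t'')\geq1$ and let $t''\to t_j$.
If $t<t_j$, we apply it between $t$ and $t''\in(t,t_j)$, use $\lambda_j(t'')<1$ and again let $t''\to t_j$. In both cases
$$\min\{\lambda_j(t),\lambda_j(t)^{-1}\}\leq\frac{1}{1+b(t-t_j)^2}\leq1-\frac b2(t-t_j)^2.$$
So the index $j$ contributes at most $\log(2/b)+2\log(1/|t-t_j|)$.
\end{proof}

\begin{cor}\label{smallloss}
The condition
\begin{equation}\label{integrable}
\int_1^\infty\frac{\ell_K(r)}{r^{N+1}}\,dr<\infty
\end{equation}
holds in the following cases:
\begin{itemize}
\item[\bf(i)] $K\subset U_{1/2}$ is star-shaped with respect to every point of a ball $\overline U_a$.
\item[\bf(ii)] $K=K_t$ belongs to an expanding family and $t$ lies outside a certain set $Z$ of logarithmic capacity zero.
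\end{itemize}
\end{cor}

\begin{proof}
By the max-min principle $\lambda_j(K_t,r)$ is continuous in $r$ and monotone in $t$.
Hence $\ell_{K_t}(r)$ is a Borel function of $(t,r)$.

In case (i) the family $K_t:=(1+t)K$ is expanding. Indeed, for $x\in K$ and $|y|\leq a$ the point $(1+t)x+(t'-t)y$
is $1+t'$ times a convex combination of $x$ and $y$. A dilation by $1+t$ transforms the pair $(g_R,h_R)$ into a common
multiple of $(g_{(1+t)R},h_{(1+t)R})$, so that $\ell_{K_t}(R)=\ell_K((1+t)R)$.
Integrating Lemma \ref{cartan} over $t$ we find
$$\int_R^{2R}\ell_K(r)\,dr=R\int_0^1\ell_{K_t}(R)\,dt\leq CR^N,\qquad R\geq1.$$
Thus the interval $[R,2R]$ contributes $\cO(1/R)$ to \eqref{integrable}, and we sum over $R=1,2,4,\dots$

In case (ii) let $Z$ be the Borel set of those $t$ for which \eqref{integrable} fails.
Suppose that it has positive capacity. By Frostman's theorem \cite[section 3.3]{ransford} it then carries a
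probability measure $\sigma$ with $\sup_{t'}\int\log(1/|t-t'|)\,d\sigma(t)<\infty$.
Lemma \ref{cartan} gives $\int\ell_{K_t}(r)\,d\sigma(t)\leq Cr^{N-1}$. By Tonelli's theorem \eqref{integrable}
holds for $\sigma$-almost all $t$, which is a contradiction.
\end{proof}

\subsection{Third step}

For $N\equiv3\pmod4$ the trivial bound $\Gamma_K\geq0$ will suffice. For the remaining dimensions we need more.

\begin{lem}\label{large}
Let $K=-K$ be a convex obstacle. Then
$$\liminf_{r\to\infty}r^{-N}\Gamma_K(r)\geq2\pi\beta\,\kappa|K|.$$
\end{lem}

\begin{proof}
Let $\varepsilon>0$ be smaller than the inradius of $K$, and let
$K^\varepsilon:=\{x:\dist(x,\Omega)>\varepsilon\}$. This set is open and convex and contains the origin.
We write $A(\varepsilon)$ for its surface area. For scalar $f\in\Lz(S)$ put
$$\cE f(x):=\int_Se^{rx\cdot\xi}f(\xi)\,d\xi,\qquad\cF f(x):=\int_Se^{\ie rx\cdot\xi}f(\xi)\,d\xi.$$
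We count large singular values first for $\cF$, then for $\cE$ and finally for $Q_{K,r}$.
In parts (a) to (c) the number $\varepsilon$ is fixed and $r\to\infty$.

\smallskip
{\bf(a)} Choose a smooth function $\varphi:\rz^N\to[0,1]$ that is positive exactly on $K^\varepsilon$,
and let $\tilde\varphi(y):=\int e^{-\ie x\cdot y}\varphi(x)\,dx$. The operator $W$ in $\Lz(S)$ with kernel
$(r/2\pi)^{N-1}\tilde\varphi(r(\xi-\xi'))$ satisfies
$$\skp{Wf}{f}=(r/2\pi)^{N-1}\int\varphi\,|\cF f|^2\,dx.$$
It is nonnegative and, by Schur's test, bounded uniformly in $r$. In the integral over $S^k$ for $\tr W^k$ we substitute
$\xi_l=\xi_1+y_l/r$ for $l\geq2$. As $\tilde\varphi$ decays rapidly, dominated convergence reduces the integrals over $y_l$
to convolutions on the tangent plane $\xi_1^\perp$. On $\xi^\perp$ the function $\tilde\varphi$ is the Fourier transform of
$\varphi_\xi(y):=\int_\rz\varphi(y+t\xi)\,dt$. Therefore
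$$(2\pi/r)^{N-1}\tr W^k\longrightarrow\int_S\int_{\xi^\perp}\varphi_\xi(y)^k\,dy\,d\xi,\qquad k\geq1.$$
By Weierstrass' theorem the power $t^k$ may be replaced by any continuous function of $t$ that vanishes near $0$.
By Cauchy's surface area formula the set of all $(\xi,y)$ with $\varphi_\xi(y)>0$ has measure $v_{N-1}A(\varepsilon)$.
Hence at least
\begin{equation}\label{count}
\big(v_{N-1}A(\varepsilon)-o(1)\big)(r/2\pi)^{N-1}
\end{equation}
eigenvalues of $W$ exceed $1/r$.

\smallskip
{\bf(b)} We pass to $\cE$ by a transformation of Vekua's type \cite{vekua}. For $s>0$ the Bessel functions satisfy
$$\int_0^zJ_0\big(\sqrt{z^2-t^2}\big)I_s(t)\,dt=\int_0^zJ_s(t)\,dt.$$
Indeed, the Laplace transforms of $I_s$ and $J_s$ are $(p+\sqrt{p^2\mp1})^{-s}/\sqrt{p^2\mp1}$, and
$\int_t^\infty e^{-pz}J_0(\sqrt{z^2-t^2})\,dz=e^{-t\sqrt{p^2+1}}/\sqrt{p^2+1}$. So both sides have the same transform.
Differentiation gives
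\begin{equation}\label{bessel}
J_s(z)=I_s(z)-z\int_0^z\frac{J_1(\sqrt{z^2-t^2})}{\sqrt{z^2-t^2}}\,I_s(t)\,dt.
\end{equation}
If $f$ is a spherical harmonic of degree $k$, then with $z=r|x|$ and $s=k+N/2-1$
$$\cE f(x)=(2\pi)^{N/2}z^{1-N/2}I_s(z)f\Big(\frac{x}{|x|}\Big),\qquad
\cF f(x)=\ie^k(2\pi)^{N/2}z^{1-N/2}J_s(z)f\Big(\frac{x}{|x|}\Big).$$
Let $V$ be the unitary operator that multiplies harmonics of degree $k$ by $\ie^{-k}$.
The kernel in \eqref{bessel} does not depend on $s$, and $|J_1(t)/t|\leq1/2$. Thus for all $f\in\Lz(S)$
$$|\cF Vf(x)|\leq(1+r^2)\max_{0\leq t\leq1}|\cE f(tx)|,\qquad|x|\leq1.$$
If $x\in K^\varepsilon$, then $tx+U_\varepsilon\subset K$ for $0\leq t\leq1$. The mean value formula
$$\cE f(tx)\int_{U_\varepsilon}e^{ry_1}\,dy=\int_{tx+U_\varepsilon}\cE f$$
shows $|\cE f(tx)|\leq Cr^Ne^{-r\varepsilon}\|\cE f\|_{\Lz(K)}$. Together with (a) it follows that the number of singular values
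of $\cE:\Lz(S)\to\Lz(K)$ exceeding $r^{-C}e^{r\varepsilon}$ is at least \eqref{count}.

\smallskip
{\bf(c)} Let $\mathcal Z\subset\Lz(S)$ be spanned by the corresponding singular vectors, and let $\mathcal Z^q$ be the space of
$q$-form valued functions with all components in $\mathcal Z$. Every $f\in\mathcal Z^q$ has the form $f=\cE^*\phi=\hat\phi$,
where $\phi\in\Lz(K)\subset X_K$ depends linearly on $f$ and
$$g_r(\phi)\leq\|\phi\|_{\Lz}^2\leq r^{C}e^{-2r\varepsilon}\|f\|^2.$$
The compression to $\mathcal Z^q$ of the multiplication by $\Pi$ lies between $0$ and $\id$ and has trace
$\binom{N-1}{q}\dim\mathcal Z$. So $\|\Pi f\|^2\geq\|f\|^2/r$ on a subspace of dimension at least
$\big(\binom{N-1}{q}-\binom Nq/r\big)\dim\mathcal Z$.

Since $K=-K$, the space $X_K$ splits into the sources with even and with odd components. This splitting is orthogonal
for both $g_r$ and $h_r$, and by \eqref{formh} we have $h_r(\phi)=\pm c_Nr^{N-2}\|\Pi\hat\phi\|^2$ on the two parts.
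The quadratic form of $|Q_{K,r}|$ is therefore $|c_N|r^{N-2}\|\Pi\hat\phi\|^2$. The max-min principle yields
\begin{equation}\label{countmu}
\#\{j:|\mu_j(K,r)|\geq r^{-C}e^{2r\varepsilon}\}\geq\Big(\binom{N-1}{q}v_{N-1}A(\varepsilon)-o(1)\Big)(r/2\pi)^{N-1}.
\end{equation}

\smallskip
{\bf(d)} By definition
$$\Gamma_K(r)=2r\int_0^\infty\#\{j:|\mu_j(K,r)|>e^{2r\varepsilon}\}\,d\varepsilon.$$
We estimate the integrand by \eqref{countmu}, applied to $\varepsilon'>\varepsilon$, and let $\varepsilon'\to\varepsilon$
after $r\to\infty$. The function $A$ is monotone, hence continuous almost everywhere, and by the coarea formula its integral up to
the inradius is $|K|$. Fatou's lemma gives
$$\liminf_{r\to\infty}r^{-N}\Gamma_K(r)\geq2\binom{N-1}{q}\frac{v_{N-1}}{(2\pi)^{N-1}}|K|=2\pi\beta\,\kappa|K|.$$
\end{proof}

\subsection{Fourth step}

\begin{proof}{\bf of the Main Theorem }
The upper bound is contained in Lemma \ref{upper}. In the cases (i) and (iii) we translate and dilate $K$ so that
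Corollary \ref{smallloss} (i) applies, with $K=-K$ in case (iii). In case (ii) we take $Z$ from Corollary \ref{smallloss} (ii).
Then \eqref{integrable} holds in all three cases.

In the cases (i) and (ii) we have $\sin(N\pi/2)=-1$ and use $\Gamma_K\geq0$. In case (iii) we use Lemma \ref{large}.
With \eqref{nu} and \eqref{gainloss} we always get
$$\frac1\pi\log|\delta_K(r)|-2\sin\frac{N\pi}{2}\,\nu(r)\geq\big(2\alpha\kappa|K|-o(1)\big)r^N-\frac1\pi\ell_K(r).$$
Let $0<b<2N\alpha\kappa|K|$. By Theorem \ref{sumrule} and \eqref{integrable} there are constants $\rho_0\geq2$ and $C_0$ such that
\begin{equation}\label{final}
\sum_{\rho\leq|\omega|\leq R}m(\omega)\frac{\sin N\vartheta(\omega)}{|\omega|^N}\geq b\log\frac R\rho-C_0,
\qquad\rho_0\leq\rho\leq R/4.
\end{equation}
Taking $\rho=\rho_0$, letting $R\to\infty$ and then $b\to2N\alpha\kappa|K|$ proves \eqref{density}.

Now fix $b$, and fix $L\geq4$ with $b\log L\geq C_0+1$. For $R\geq L\rho_0$ we take $\rho=R/L$ in \eqref{final}.
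The right hand side is at least $1$, and each pole, counted with multiplicity, contributes at most $(L/R)^N$ to the left hand side.
Hence there are at least $L^{-N}R^N$ poles with $R/L\leq|\omega|\leq R$ and $\sin N\vartheta(\omega)>0$.
This proves \eqref{order} and completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{baum} Baum, C. E., `The singularity expansion method', in {\it Transient Electromagnetic Fields},
Springer, Berlin, (1976), 129--179.

\bibitem{beale} Beale, J. T., `Purely imaginary scattering frequencies for exterior domains',
{\it Duke Math. J.}, 41, (1974), 607--637.

\bibitem{bs} Birman, M. Sh., Solomyak, M. Z., `Weyl asymptotics of the spectrum of the Maxwell operator for domains
with a Lipschitz boundary', {\it Vestnik Leningrad Univ. Math.}, 20, (1987), 15--21.

\bibitem{caetano} Caetano, A. M., Chandler-Wilde, S. N., Claeys, X., Gibbs, A., Hewett, D. P., Moiola, A.,
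`Integral equation methods for acoustic scattering by fractals', {\it Proc. R. Soc. A}, 481, (2025), 20230650.

\bibitem{cws} Chandler-Wilde, S. N., Sadeghi, S., `Integral equation methods for scattering by general compact obstacles:
wavenumber-explicit estimates', arXiv:2601.19456, (2026).

\bibitem{chrpot} Christiansen, T. J., `Several complex variables and the distribution of resonances in potential scattering',
{\it Comm. Math. Phys.}, 259, (2005), 711--728.

\bibitem{chrgeneric} Christiansen, T. J., `Several complex variables and the order of growth of the resonance counting function
in Euclidean scattering', {\it Int. Math. Res. Not.}, (2006), Art. ID 43160.

\bibitem{chreven} Christiansen, T. J., `Lower bounds for resonance counting functions for obstacle scattering in even dimensions',
{\it Amer. J. Math.}, 139, (2017), 617--640.

\bibitem{chrsharp} Christiansen, T. J., `A sharp lower bound for a resonance-counting function in even dimensions',
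{\it Ann. Inst. Fourier}, 67, (2017), 579--604.

\bibitem{df} Demchenko, M. N., Filonov, N. D., `Spectral asymptotics of the Maxwell operator on Lipschitz manifolds with boundary',
{\it Amer. Math. Soc. Transl. Ser. 2}, 225, (2008), 73--90.

\bibitem{dz} Dyatlov, S., Zworski, M., {\it Mathematical Theory of Scattering Resonances},
Amer. Math. Soc., Providence, (2019).

\bibitem{filonov} Filonov, N., `Weyl asymptotics of the spectrum of the Maxwell operator in Lipschitz domains of arbitrary dimension',
{\it St. Petersburg Math. J.}, 25, (2014), 117--149.

\bibitem{gs} Gohberg, I. C., Sigal, E. I., `An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e',
{\it Math. USSR Sb.}, 13, (1971), 603--625.

\bibitem{lpbook} Lax, P. D., Phillips, R. S., {\it Scattering Theory}, Academic Press, New York, (1967).

\bibitem{lp} Lax, P. D., Phillips, R. S., `Decaying modes for the wave equation in the exterior of an obstacle',
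{\it Comm. Pure Appl. Math.}, 22, (1969), 737--787.

\bibitem{levin} Levin, B. Ja., {\it Distribution of Zeros of Entire Functions}, Amer. Math. Soc., Providence, (1964).

\bibitem{melrose} Melrose, R. B., `Polynomial bound on the distribution of poles in scattering by an obstacle',
{\it Journ\'ees \'Equations aux D\'eriv\'ees Partielles}, Saint-Jean-de-Monts, (1984).

\bibitem{oswz} Oltman, I., Spence, E. A., Wunsch, J., Zou, Y. J., `Maxwell's equations in exterior domains:
nontrapping resolvent estimates and analysis of PML truncation', arXiv:2612.07811, (2026).

\bibitem{pauly} Pauly, D., `Complete low frequency asymptotics for time-harmonic generalized Maxwell equations
in nonsmooth exterior domains', {\it Asymptot. Anal.}, 60, (2008), 125--184; arXiv:1105.4088.

\bibitem{picard} Picard, R., `An elementary proof for a compact imbedding result in generalized electromagnetic theory',
{\it Math. Z.}, 187, (1984), 151--164.

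\bibitem{ransford} Ransford, T., {\it Potential Theory in the Complex Plane}, Cambridge Univ. Press, Cambridge, (1995).

\bibitem{szscaling} Sj\"ostrand, J., Zworski, M., `Complex scaling and the distribution of scattering poles',
{\it J. Amer. Math. Soc.}, 4, (1991), 729--769.

\bibitem{szconvex} Sj\"ostrand, J., Zworski, M., `Asymptotic distribution of resonances for convex obstacles',
{\it Acta Math.}, 183, (1999), 191--253.

\bibitem{stefanovquasi} Stefanov, P., `Quasimodes and resonances: sharp lower bounds',
{\it Duke Math. J.}, 99, (1999), 75--92.

\bibitem{stefanovball} Stefanov, P., `Sharp upper bounds on the number of the scattering poles',
{\it J. Funct. Anal.}, 231, (2006), 111--142.

\bibitem{vekua} Vekua, I. N., {\it New Methods for Solving Elliptic Equations}, North-Holland, Amsterdam, (1967).

\bibitem{vodev} Vodev, G., `Sharp bounds on the number of scattering poles for perturbations of the Laplacian',
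{\it Comm. Math. Phys.}, 146, (1992), 205--216.

\bibitem{weck} Weck, N., `Maxwell's boundary value problem on Riemannian manifolds with nonsmooth boundaries',
{\it J. Math. Anal. Appl.}, 46, (1974), 410--437.

\bibitem{weckwitsch} Weck, N., Witsch, K. J., `Complete low frequency analysis for the reduced wave equation with
variable coefficients in three dimensions', {\it Comm. Partial Differential Equations}, 17, (1992), 1619--1663.

\bibitem{zworski} Zworski, M., `Sharp polynomial bounds on the number of scattering poles',
{\it Duke Math. J.}, 59, (1989), 311--323.

\bibitem{survey} Zworski, M., `Mathematical study of scattering resonances', {\it Bull. Math. Sci.}, 7, (2017), 1--85.

\end{thebibliography}

\end{document}
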